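\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\psd}{\mathcal{S}^n_+}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\distb}{\overline{\textup{dist}}_F}
\newcommand{\KL}[2]{\textup{KL}(#1\,\|\,#2)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\law}{law}

\title{Subexponential linear programs do not approximate\\ the PSD cone, even on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

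\begin{document}
\maketitle

\begin{abstract}
A standard way to make a semidefinite program cheaper is to replace the $n\times n$ positive semidefinite (PSD) constraint by linear inequalities or by small PSD constraints, possibly in additional variables. We show that this fails for a \emph{typical} objective function unless the replacement is very large. If a relaxation is described by $N$ PSD constraints of order $k$, and $s=k\ln(nN)$, then with high probability it contains the matrix with unit diagonal and random off-diagonal entries $\pm s^{-1/2-o(1)}$.

Consequently, a linear program that bounds the largest eigenvalue of a Gaussian matrix within a constant factor has $\exp(n^{1-o(1)})$ inequalities. This improves Fawzi's bound $\exp(cn^{1/3})$, and the exponent $1$ is optimal. We also determine, up to a factor $n^{o(1)}$, the best ratio attainable by linear programs of any given size. Finally, we show that every conic relaxation with $s\le n^{1-\Omega(1)}$ has normalized Frobenius distance $1-o(1)$ from the PSD cone. The main tool is a dimension-free positivity theorem for ``Gaussian distributions'' whose covariance matrix is random and indefinite.
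\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $\mathcal{S}^n$ be the space of real symmetric $n\times n$ matrices and $\psd$ the PSD cone. In a large semidefinite program (SDP), most of the cost comes from the constraint $X\in\psd$. Blekherman, Dey, Molinaro and Sun~\cite{BDMS} studied what is lost when only $k\times k$ principal submatrices are required to be PSD. Using matrices with the restricted isometry property, they showed that this relaxation stays at constant Frobenius distance from $\psd$ even when $k$ is a small constant times $n$.

Principal submatrices are only one option. One can use second-order cone constraints, add cutting planes, or introduce new variables by lift-and-project. New variables can help enormously: a polytope approximating the Euclidean ball needs exponentially many facets, yet it can be the projection of a polytope with linearly many~\cite{BN}. Also, a relaxation that fails for one carefully chosen objective function may still work for most of them. This leads to the following question.

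\begin{quote}\it
Can a moderate number of linear inequalities or small PSD constraints, in any number of additional variables, replace the PSD cone for a typical objective function?
\end{quote}

Fawzi~\cite{Fawzi} formalized this question through the Gaussian width and proved that $\exp(cn^{1/3})$ linear inequalities are necessary. On the other hand, $\exp(O(n))$ are sufficient~\cite{AS}. Song and Parrilo~\cite{SP} extended the lower bound to PSD constraints of order $k$. Both papers leave open whether their bounds are tight. We show that the correct exponent for linear programs is $1$.

\subsection{Problem setup}

We use the following general model of a relaxation. Throughout, $n\ge 8$ and $1\le k\le n$.

\begin{definition}[Lift]
A set $K\subseteq\mathcal{S}^n$ has an \emph{$(N,k)$-lift} if
$$K=\{\pi(z)\,:\,z\in\mathcal{A},\ Z_1(z)\succeq0,\dots,Z_N(z)\succeq 0\},$$
where $\mathcal{A}$ is an affine space of any finite dimension, and $\pi:\mathcal{A}\to\mathcal{S}^n$ and $Z_i:\mathcal{A}\to\mathcal{S}^k$ are affine maps. We call $s=k\ln(nN)$ the \emph{complexity} of the lift.
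\end{definition}

Linear programs (LPs) correspond to $k=1$, and second-order cone programs to $k=2$. As usual for extended formulations, $K$ does not depend on the objective function.

We measure quality in two ways. Let $W$ be a symmetric Gaussian matrix with independent centered entries on and above the diagonal, of variance $2$ on the diagonal and $1$ off it. The \emph{Gaussian width} of $K$ is the average optimal value
$$w(K)=\E\sup_{X\in K}\ip{W}{X}.$$
For $\cD=\{X\in\psd:\Tr X=1\}$ we have $w(\cD)=\E\lambda_{\max}(W)$, which is at most $2\sqrt n$ and asymptotic to it. For a cone $K$ we also use the \emph{normalized Frobenius distance} of~\cite{BDMS}, which never exceeds $1$:
$$\distb(K,\psd)=\sup_{X\in K,\ \|X\|_F=1}\ \inf_{Y\in\psd}\|X-Y\|_F.$$

Our lower bounds only use that $K$ contains the \emph{cut matrices} $xx^\top$, $x\in\{\pm1\}^n$. They therefore apply to relaxations of the cut polytope and of the elliptope as well.

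Section~\ref{sec:res} states the results, and Section~\ref{sec:con} discusses what remains open. Section~\ref{sec:pre} collects the background, and the proofs follow it.

\section{Our results}\label{sec:res}

\subsection{Lower bounds}

The main theorem exhibits one random matrix that belongs, with high probability, to any given relaxation of low complexity.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Suppose that $K$ contains all cut matrices and has a lift of complexity $s$, and set
$$\theta(s)=s^{-1/2}\exp\big(-C_0\sqrt{\ln s}\big).$$
Let $S$ be a symmetric matrix with zero diagonal and independent uniform signs above it. Then $I+\theta(s)S\in K$ with probability at least $1-n^{-2}$.
\end{theorem}

The smallest eigenvalue of $S$ is about $-2\sqrt n$, so this matrix is far from PSD when $s\le n^{1-\Omega(1)}$. The exponent $1/2$ is optimal, since a single principal submatrix of order $k$ already excludes $I+Ck^{-1/2}S$ for a large constant $C$. Choosing $S$ to be the sign pattern of the objective function gives the following.

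\begin{theorem}\label{thm:width}
Under the assumptions of Theorem~\ref{thm:main}, $w(K)\ge\theta(s)n^2/2$. In particular, if $P\supseteq\cD$ has an $(N,k)$-lift and $w(P)\le R\,w(\cD)$, then for an absolute constant $C$,
$$k\ln(nN)\ \ge\ \frac{n}{R^2}\,\exp\big(-C\sqrt{\ln n}\big).$$
\end{theorem}

For comparison, the bound of~\cite{SP}, which contains that of~\cite{Fawzi}, is
$$\ln N\gtrsim\min\big\{(n/R^2)^{1/3},\ \sqrt{n/k}\,/R\big\}.$$

Here are two concrete consequences for an LP relaxation of the cut polytope with $\exp(n^\alpha)$ inequalities, where $0<\alpha<1$. First, its expected value on the Sherrington--Kirkpatrick problem $\max_{x\in\{\pm1\}^n}x^\top Wx$ is at least $n^{2-\alpha/2-o(1)}$, while the eigenvalue bound is $O(n^{3/2})$. Second, for Max-Cut on the random graph $G(n,1/2)$, it typically reports a cut containing at least a $\frac12+n^{-\alpha/2-o(1)}$ fraction of the edges, while the eigenvalue bound is $\frac12+O(n^{-1/2})$. To see this, take $S_{ab}=-1$ exactly on the edges.

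The same method shows that in Frobenius distance these relaxations are asymptotically as bad as possible.

\begin{theorem}\label{thm:frob}
There is an absolute constant $C$ such that the following holds for large $n$. If a cone $K\supseteq\psd$ has a lift of complexity $s\le n\exp(-C\sqrt{\ln n})$, then
$$\distb(K,\psd)\ge1-\exp\big(-\sqrt{\ln n}\big).$$
\end{theorem}

The witness here is close to $I-t\,\Gamma\Gamma^\top$ for a tall Gaussian matrix $\Gamma$, and so is a relative of the restricted isometry construction of~\cite{BDMS}. Theorems~\ref{thm:main} and~\ref{thm:width} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:frob} in Section~\ref{sec:frob}.

Other lower bounds for extended formulations address different regimes. The exponential bound of~\cite{BFPS} concerns a particular spectrahedron and worst-case approximation with constant entrywise $\ell_1$ error. The results of~\cite{CLRS,KMR} transfer Sherali--Adams lower bounds to all LPs, with at least a polynomial increase in the number of variables. Random sparse constraint satisfaction problems are treated in~\cite{BR}.

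\subsection{Upper bounds}

A simple sparse relaxation shows that Theorem~\ref{thm:width} is essentially tight for LPs.

\begin{theorem}\label{thm:upper}
For $2\le k\le n$ there are sets $P_1,P_2\supseteq\cD$ of Gaussian width $O(\sqrt{n/k})\,w(\cD)$ such that, within the hyperplane $\Tr X=1$:
\begin{enumerate}
\item $P_1$ is defined by at most $8(n/k)^2$ PSD principal submatrices of order at most $k$;
\item $P_2$ is defined by $n^{O(k)}$ linear inequalities.
\end{enumerate}
\end{theorem}

Thus the best ratio for an LP with $\exp(n^\alpha)$ inequalities is $n^{(1-\alpha)/2+o(1)}$. It is attained by sparse cuts $v^\top Xv\ge0$ in the original variables, so additional variables gain at most a factor $n^{o(1)}$. The proof is in Section~\ref{sec:upper}.

\subsection{Gaussians with a random indefinite covariance matrix}

The method of~\cite{Fawzi} is inspired by the $\Omega(n^{1/3})$ communication lower bound for the Vector-in-Subspace problem~\cite{KR}. That problem has complexity $\Theta(\sqrt n)$~\cite{Raz,Wang}, so one should not expect an argument that tolerates constant error to pass $\exp(\sqrt n)$. We work with exponentially small errors instead.

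If $x$ were Gaussian with covariance $\Sigma$, then averaging lifts of $xx^\top$ would give a lift of $\Sigma$. We imitate this for $\Sigma=I+\rho(G+G^\top)$, where $G\in\R^{m\times m}$ has independent standard Gaussian entries. For a function $f$ on $\R^m$ that is square-integrable for the standard Gaussian measure, define
\begin{equation}\label{eq:def}
(\cE_{\rho,D}f)(G)=\sum_{j=0}^D\frac{\rho^j}{j!}\,\ip{a_{2j}(f)}{H_j(G)}.
\end{equation}
Here $H_j$ is the $j$th Hermite tensor and $a_{2j}(f)=\E\nabla^{2j}f$ (see Section~\ref{sec:pre}), and we identify $(\R^{m\times m})^{\otimes j}$ with $(\R^m)^{\otimes 2j}$. This operator maps $1$ to $1$ and $x_ax_b$ to $\Sigma_{ab}$. It is a form of pseudo-calibration~\cite{BHKKMP}, which was applied to LPs in~\cite{BR}.

When $m\gg\rho^{-2}$ the matrix $\Sigma$ is typically indefinite, so for typical $G$ some nonnegative function receives a negative value. Our main technical result is that this almost never happens to a \emph{fixed} function. Write $f_-=\max(-f,0)$ and $f_+=\max(f,0)$.

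\begin{theorem}\label{thm:pos}
There is an absolute constant $C_1$ such that for every integer $D\ge2$, every $0\le\rho\le D^{-1/2}\exp(-C_1\sqrt{\ln D})$, every dimension $m$ and every $f\ge0$,
\begin{equation}\label{eq:adm}
\|(\cE_{\rho,D}f)_-\|_2\le e^{-D}\|f\|_2.
\end{equation}
\end{theorem}

The proof, in Section~\ref{sec:pos}, is an induction on scales. By duality it is enough to treat densities $f$ that are sub-Gaussian around their mean. After removing the mean, adding noise so that only an $\e$ fraction of the variance survives reduces $\ln\|f\|_2$ from $O(D)$ to $O(\e^2D)$. For the smoothed function we can therefore use \eqref{eq:adm} with $(\rho,D)$ replaced by roughly $(\rho/\e,\e^2D)$. This gives positivity for only a modest set of matrices $G$. However, moving $G$ by a distance $O(\sqrt D)$ changes the covariance so little that the change can be realized by a true Gaussian measure. So positivity extends to a neighborhood of that set, and concentration of measure gives failure probability $e^{-\Omega(D)}$. Each step loses only a constant factor in $\rho^2D$.

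\section{Conclusion and open questions}\label{sec:con}

Table~\ref{tab} summarizes the bounds on the Gaussian width. For linear and second-order cone programs of every size, the exponent is now known.

\begin{table}[h]
\centering
\caption{The best ratio $w(P)/w(\cD)$ for $\ln N=n^{\alpha+o(1)}$ and $k=n^{\beta+o(1)}$, up to factors $n^{o(1)}$}\label{tab}
\smallskip
\begin{tabular}{|c|c|c|c|}
\hline
Regime & Lower bound in~\cite{Fawzi,SP} & Lower bound (Thm~\ref{thm:width}) & Upper bound (Thm~\ref{thm:upper})\\
\hline
$\beta=0$ & $n^{(1-3\alpha)/2}$ & $n^{(1-\alpha)/2}$ & $n^{(1-\alpha)/2}$\\
\hline
$\alpha=0$ & $n^{(1-\beta)/2}$ & $n^{(1-\beta)/2}$ & $n^{(1-\beta)/2}$\\
\hline
general & $n^{(1-2\alpha-\max(\alpha,\beta))/2}$ & $n^{(1-\alpha-\beta)/2}$ & $n^{(1-\max(\alpha,\beta))/2}$\\
\hline
\end{tabular}
\end{table}

Two gaps remain. First, we lose a factor $\exp(O(\sqrt{\ln n}))$. For this reason we do not obtain $\exp(\Omega(n))$ for LPs, and the bound of~\cite{SP} can be sharper when $N$ is polynomial. Does Theorem~\ref{thm:pos} hold for $\rho\le cD^{-1/2}$? Second, when both $k$ and $\ln N$ are powers of $n$, our lower bound involves their product and the upper bound their maximum. A version of Theorem~\ref{thm:pos} for PSD-valued functions could close this gap.

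\section{Notation and Preliminaries}\label{sec:pre}

The letter $C$ denotes absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $\|\cdot\|_{op}$ and $\|\cdot\|_*$ for the operator and trace norms. The standard Gaussian measure on any Euclidean space is $\gamma$. Unless stated otherwise, expectations, densities and the norms $\|\cdot\|_p$ refer to $\gamma$.

\subsection{Hermite expansions}

The facts below can be found in~\cite{Janson}. For $f\in L^p(\gamma)$ with $p>1$, the function
$$\widehat f(y)=\E f(x+y)=\E\big[f(x)e^{\ip xy-|y|^2/2}\big]$$
is entire and determines $f$. Let $a_j(f)=\nabla^j\widehat f(0)$ and $H_j(x)=\E_\xi(x+\mathrm{i}\xi)^{\otimes j}$. A function $f\in L^2$ is the orthogonal sum of its components
$$f^{=j}=\ip{a_j(f)}{H_j}/j!,\qquad\text{and}\qquad\|f^{=j}\|_2^2=|a_j(f)|^2/j!.$$
Averaging $f$ over some coordinates sets the corresponding variables of $\widehat f$ to zero.

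For $t\in[0,1]$, the noise operator $T_tf(x)=\E_\xi f(tx+\sqrt{1-t^2}\,\xi)$ preserves nonnegativity and replaces $\widehat f(y)$ by $\widehat f(ty)$. We use hypercontractivity in the two forms
$$\|T_tf\|_2\le\|f\|_{1+t^2},\qquad\|f^{=j}\|_4\le3^{j/2}\|f^{=j}\|_2.$$

For a matrix $Y$ let $L_Y=\sum_{a,b}Y_{ab}\partial_a\partial_b$. Directly from \eqref{eq:def}, and using $(2j)!/j!\le(2j)^j$,
\begin{equation}\label{eq:basic}
\widehat{\cE_{\rho,D}f}(Y)=\sum_{j\le D}\frac{\rho^j}{j!}L_Y^j\widehat f(0),\qquad
\|(\cE_{\rho,D}f)^{=j}\|_2^2\le(2j\rho^2)^j\,\|f^{=2j}\|_2^2.
\end{equation}
We take $C_1$ large enough that $\rho^2D\le1/100$ in Theorem~\ref{thm:pos}. Then $\cE_{\rho,D}$ is a contraction in $L^2$.

\subsection{Probability}

Let $\textup{KL}$ denote relative entropy, and for a probability density $u$ put $\Ent(u)=\KL{u\gamma}{\gamma}$. We use the chain rule, the data processing inequality, and the variational formula
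$$\ln\E_\nu e^{\phi}=\max_{\nu'}\big(\E_{\nu'}\phi-\KL{\nu'}{\nu}\big),$$
whose maximizer has density proportional to $e^\phi$ with respect to $\nu$. We also need the following inequalities of Gross, Talagrand and Maurey; see~\cite{Ledoux}. Here $W_2$ is the quadratic Wasserstein distance.

\begin{theorem}\label{thm:gauss}
For every probability density $u$,
$$\Ent(u)\le\tfrac12\E\big[u\,|\nabla\ln u|^2\big]\qquad\text{and}\qquad W_2(u\gamma,\gamma)^2\le2\Ent(u).$$
If two sets $A,A'$ are at distance at least $R$, then $\gamma(A)\gamma(A')\le e^{-R^2/4}$.
\end{theorem}

Finally, nearby Gaussian measures are comparable in any dimension.

\begin{lemma}\label{lem:ratio}
Let $\Sigma\succeq I/2$, and let $E$ be real symmetric with $|E|\le1/80$. Let $r_t$ be the ratio of the densities of $\mathcal N(a+v,\Sigma+tE)$ and $\mathcal N(a,\Sigma)$, continued analytically to complex $|t|\le4$. Then $r_t$ and $1/r_t$ have norm at most $\exp(C+C|v|^2)$ in $L^2(\mathcal N(a,\Sigma))$.
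\end{lemma}

\begin{proof}
After an affine change of variables, we may assume that $a=0$, $\Sigma=I$, and $tE$ is diagonal with entries $e_i$ satisfying $\sum|e_i|^2\le1/100$. This at most doubles $|v|^2$. Now $r_t$ is the product of the factors
$$r^{(i)}(x_i)=(1+e_i)^{-1/2}\exp\Big(\frac{x_i^2}{2}-\frac{(x_i-v_i)^2}{2(1+e_i)}\Big).$$
For $q=\pm2$, Gaussian integration gives
$$\E|r^{(i)}|^q=|1+e_i|^{-q/2}\Big(1-q\,\mathrm{Re}\frac{e_i}{1+e_i}\Big)^{-1/2}e^{O(v_i^2)}=e^{O(|e_i|^2+v_i^2)},$$
because the terms linear in $e_i$ cancel. Multiplying over $i$ proves the lemma.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:width}: Averaging a lift}\label{sec:main}

We first show that a random averaging rule that is almost positive on each fixed function produces points of $K$. The normalization in the proof plays the role of the rescaling in~\cite{BDP}.

\begin{lemma}\label{lem:lift}
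Let $K$ be as in Theorem~\ref{thm:main}. Let $\pE$ be a linear map from functions on $\{\pm1\}^n$ to random variables such that
$$\pE1=1,\qquad\|\pE f\|_2\le\|f\|_\infty\ \text{ for all }f,\qquad\|(\pE f)_-\|_2\le e^{-11s}\|f\|_\infty\ \text{ for }f\ge0.$$
Then $\frac12(I+\pE[xx^\top])\in K$ with probability at least $1-n^{-2}$.
\end{lemma}

\begin{proof}
Put $Q=nN$. For each $x$ choose a feasible point $z(x)$ with $\pi(z(x))=xx^\top$, and let $\mathcal Z$ be the convex hull of these points. Restrict the $i$th block to the span of the ranges of the matrices $Z_i(z(x))$.

We begin by finding a well-centered lift of $I$. Let $z^*$ maximize $\sum_i\ln\det Z_i$ over $\mathcal Z$. First-order optimality gives $\sum_i\Tr\big(Z_i(z^*)^{-1}Z_i(z(x))\big)\le Nk$, and so $Z_i(z(x))\preceq Nk\,Z_i(z^*)$ for all $i$ and $x$. The set $\pi(\mathcal Z)$ contains all matrices $I\pm(e_ae_b^\top+e_be_a^\top)$ with $a\ne b$. Hence it contains $I-(\pi(z^*)-I)/(n^2-1)$, which we write as $\pi(z')$ with $z'\in\mathcal Z$. The point $z^\circ=n^{-2}z^*+(1-n^{-2})z'$ then satisfies $\pi(z^\circ)=I$. After a congruence in each block we may assume that
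$$Z_i(z^\circ)=I,\qquad0\preceq Z_i(z(x))\preceq n^2Nk\,I\preceq Q^3I.$$

Since $\pE1=1$, the random point $\tilde z=\pE[z(x)]$ is an affine combination of the points $z(x)$. So it lies in $\mathcal A$, and $\pi(\tilde z)=\pE[xx^\top]$. It remains to show that $Z_i(\tilde z)\succeq-I$ for all $i$, since then $(z^\circ+\tilde z)/2$ is feasible.

We have $\sum_i\E|Z_i(\tilde z)|^2\le Nk^2Q^6\le Q^8$. So with probability at least $1-Q^{-4}$, all blocks have norm at most $Q^6$. In each block fix a $1/(4Q^6)$-net of the unit sphere of size at most $(12Q^6)^k\le Q^{10k}$. For a vector $v$ in the net, the function $x\mapsto v^\top Z_i(z(x))v$ takes values in $[0,Q^3]$, and therefore
$$\Pr\big(v^\top Z_i(\tilde z)v<-\tfrac12\big)\le4Q^6e^{-22s}=4Q^{6-22k}.$$
The union of these events over all $i$ and $v$ has probability at most $Q^{9-12k}\le Q^{-3}$. Outside the two exceptional events, every unit vector $v$ satisfies $v^\top Z_i(\tilde z)v\ge-\frac12-\frac{2Q^6}{4Q^6}=-1$.
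\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Let $m=n$, $D=\lceil11s\rceil$ and $\rho=D^{-1/2}\exp(-C_1\sqrt{\ln D})$. Realize $S$ as $S_{ab}=\sgn G_{ab}$ for $a<b$, and define
$$\pE f=\E\big[\cE_{\rho,D}(f\circ\sgn)(G)\,\big|\,S\big].$$
By Theorem~\ref{thm:pos} and Jensen's inequality, this map satisfies the assumptions of Lemma~\ref{lem:lift}.

Let $c_j=a_j(\sgn)$ in dimension one. Then $c_j=0$ for even $j$, $c_1=\sqrt{2/\pi}$, and $\sum_j c_j^2/j!=1$. Take $f=x_ax_b$ with $a<b$. Averaging $\cE_{\rho,D}(f\circ\sgn)$ over the entries of $G$ on and below the diagonal leaves $\sum_{j\le D}\rho^jc_j^2H_j(G_{ab})/j!$. For odd $j$ we have $\E[H_j(G_{ab})\,|\,S]=c_jS_{ab}$. So $\pE[xx^\top]=I+cS$, where
$$c=\sum_{j\le D}\frac{\rho^jc_j^3}{j!}\ \ge\ \Big(\frac2\pi\Big)^{3/2}\rho-\max_{3\le j\le D}(\rho\sqrt j)^j\ \ge\ \frac{2\rho}{5}.$$
Here we used $|c_j|\le j^{j/2}$ and $\rho^2D\le1/100$. Since $K$ is convex and contains $I$, Lemma~\ref{lem:lift} shows that with probability at least $1-n^{-2}$ it contains $I+tS$ for all $0\le t\le\rho/5$. For $C_0$ large enough, $\theta(s)\le\rho/5$. \qed

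\paragraph{Proof of Theorem~\ref{thm:width}.}
Let $S$ be the sign pattern of the off-diagonal part of $W$, which is independent of the magnitudes $|W_{ab}|$. Use the point $I+\theta(s)S$ when it belongs to $K$, and the point $I$ otherwise. This gives
$$w(K)\ge(1-n^{-2})\sqrt{2/\pi}\;\theta(s)\,n(n-1)\ge\theta(s)n^2/2.$$
If $P\supseteq\cD$, then $nP$ contains the cut matrices. So $\theta(s)n/2\le w(P)\le2R\sqrt n$. For $s\le n$ this rearranges to the stated bound, and for $s>n$ the bound is trivial. \qed

\section{Proof of Theorem~\ref{thm:frob}: A low-rank construction}\label{sec:frob}

The idea is to add auxiliary Gaussian variables and reweight them so that their variance decreases. This subtracts a matrix of low rank from the covariance of $x$. Set
$$D=\big\lfloor n\exp(-(4C_1+4)\sqrt{\ln n})\big\rfloor,\qquad\rho=D^{-1/2}\exp(-C_1\sqrt{\ln n}).$$
If the constant in Theorem~\ref{thm:frob} is large enough, then $D\ge13s$.

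We work with variables $(x,\zeta)\in\R^n\times\R^D$, and let $\Gamma$ be the upper right $n\times D$ block of $G$. Let $\omega(\zeta)$ be the density of $\mathcal N(0,I/2)$. Then $\widehat\omega(y)=e^{-|y|^2/4}$ and
\begin{equation}\label{eq:omega}
\|T_t\omega\|_2^2=(1-t^4/4)^{-D/2}\le e^{t^4D/4}.
\end{equation}
Define
$$\pE f=\E\big[\cE_{\rho,D}\big(f(\sgn x)\,\omega(\zeta)\big)\,\big|\,\Gamma\big]=\sum_{j\le D}\frac{\rho^j}{j!}\ip{a_j(f\circ\sgn)\otimes a_j(\omega)}{H_j(\Gamma)}.$$
The terms are orthogonal, and the $j$th has squared norm $b_j\|(f\circ\sgn)^{=j}\|_2^2$, where $b_j=\rho^{2j}j!\,\|\omega^{=j}\|_2^2$. Taking $t^4=j/D$ in \eqref{eq:omega} gives $b_j\le(2\rho^4Dj)^{j/2}$. Since $\rho^2D\le1/100$, it follows that $b_j\le1$ for all $j\le D$, and that $b_j\le C(\rho^4D)^2$ for $4\le j\le D$.

Thus $\pE1=1$ and $\|\pE f\|_2\le\|f\|_\infty$. For $f\ge0$, Theorem~\ref{thm:pos} and \eqref{eq:omega} give $\|(\pE f)_-\|_2\le e^{-7D/8}\|f\|_\infty\le e^{-11s}\|f\|_\infty$. By Lemma~\ref{lem:lift}, the cone $K$ contains $X=I+\pE[xx^\top]$ with probability at least $1-n^{-2}$.

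For $f=x_ax_b$ with $a\ne b$, the terms with $j=0$ or $j$ odd vanish. Since $a_2(\omega)=-I/2$, the term with $j=2$ equals $-\frac{\rho^2}{\pi}(\Gamma\Gamma^\top)_{ab}$. Therefore
$$X=-\frac{\rho^2}{\pi}\Gamma\Gamma^\top+E,\qquad\E|E|^2\le Cn+Cn^2(\rho^4D)^2,$$
where the two terms account for the diagonal and off-diagonal entries. Also $|\Gamma\Gamma^\top|\ge|\Gamma|^2/\sqrt D\ge n\sqrt D/2$ with high probability. So there is an outcome with $X\in K$ and
$$\eta:=\frac{|E|}{\frac{\rho^2}{\pi}|\Gamma\Gamma^\top|}\le C\Big(\frac1{\rho^2\sqrt{nD}}+\rho^2\sqrt D\Big)\le Ce^{-2\sqrt{\ln n}}.$$
The distance from a negative semidefinite matrix to $\psd$ equals its norm. Hence $X/|X|$ is at distance at least $(1-\eta)/(1+\eta)$ from $\psd$, which proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:upper}: Pairs of blocks}\label{sec:upper}

Partition the indices into $p\le4n/k$ groups of size at most $k/2$. Define $P_1$ by requiring that the principal submatrix on the union of any two groups is PSD.

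If $X$ satisfies these constraints, its blocks have the form $X_{ab}=X_{aa}^{1/2}U_{ab}X_{bb}^{1/2}$ with $\|U_{ab}\|_{op}\le1$. So the $a$th block row is a product of two matrices with Frobenius norms at most $\sqrt{\Tr X_{aa}}$ and $\sqrt{\Tr X}$. Summing over $a$,
\begin{equation}\label{eq:trace}
\|X\|_*\le\sum_a\sqrt{\Tr X_{aa}}\sqrt{\Tr X}\le\sqrt p\,\Tr X.
\end{equation}
Therefore $w(P_1)\le\sqrt p\;\E\|W\|_{op}=O(\sqrt{n/k})\,w(\cD)$.

To define $P_2$, require a nonnegative diagonal, and replace each constraint $X_J\succeq0$ by the inequalities $v^\top X_Jv\ge0$ for $v$ in a $1/(4n)$-net of the unit sphere. Suppose that $X\in P_2$ and that $X_J$ has smallest eigenvalue $-\lambda<0$. Then $\lambda\le\|X_J\|_{op}/(2n)\le(1+k\lambda)/(2n)$, so $\lambda\le1/n$. Hence \eqref{eq:trace} applies to $X+I/n$, and the same bound follows. \qed

\section{Proof of Theorem~\ref{thm:pos}: Induction on scales}\label{sec:pos}

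Call a pair $(\rho,D)$ \emph{admissible} if \eqref{eq:adm} holds for all dimensions and all $f\ge0$. Since $\cE_{t\rho,D}=T_t\cE_{\rho,D}$, admissibility is preserved when $\rho$ decreases. The theorem will follow by iterating the next statement.

\begin{proposition}\label{prop:step}
There is an absolute integer constant $\kappa\ge16$ with the following property. Let $\kappa\le d\le D$ and $\e=\sqrt{d/(\kappa D)}$. If $(\rho,d)$ is admissible and $\rho^2D\le\e$, then $(\e\rho/20,D)$ is admissible.
\end{proposition}

\subsection{Sub-Gaussian densities}

Every set that is not too small supports a density that is sub-Gaussian around its mean. Sub-Gaussian components of conditional Gaussian measures are also used, for a different purpose, in~\cite{Wang}.

\begin{lemma}\label{lem:piece}
Suppose $\gamma(A)\ge e^{-\tau}$. Then there are probability densities $f,h\in L^2$ and a vector $\mu$ with $|\mu|^2\le8\tau$ such that $f$ vanishes outside $A$, $\widehat f(y)=e^{\ip\mu y}\,\widehat h(y)$, and
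\begin{equation}\label{eq:subg}
\|h\|_2\le e^{\tau},\qquad\widehat h(y)\le e^{|y|^2/2}\quad\text{for all }y\in\R^m.
\end{equation}
\end{lemma}

\begin{proof}
Let $q(y)=\gamma(A-y)$, and let $y_0$ maximize $q(y)e^{-|y|^2/2}$. The maximum is at least $e^{-\tau}$ and $q\le1$, so $|y_0|^2\le2\tau$. Put $\mu=2y_0$ and
$$f(x)=\frac{\mathbf 1_A(x)\,e^{\ip x{y_0}-|y_0|^2/2}}{q(y_0)},\qquad h(x)=\frac{\mathbf 1_A(x+\mu)\,e^{-\ip x{y_0}-|y_0|^2/2}}{q(y_0)}.$$
If $X$ has density $f$, then $X-\mu$ has density $h$. This gives $\widehat f(y)=e^{\ip\mu y}\,\widehat h(y)$. By the choice of $y_0$,
$$\widehat f(y)=e^{\ip y{y_0}}\,\frac{q(y_0+y)}{q(y_0)}\le e^{\ip\mu y+|y|^2/2}\qquad\text{and}\qquad\|h\|_2\le\frac{e^{|y_0|^2/2}}{q(y_0)}\le e^\tau.\qedhere$$
\end{proof}

For a general density, hypercontractivity shows that $\ln\|T_{\sqrt t}h\|_2$ decays linearly as $t\to0$. We show that under \eqref{eq:subg} it decays quadratically. This is similar in spirit to the improved level-$d$ inequalities for global functions~\cite{KLM}. We first prove a version for entropy.

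\begin{lemma}\label{lem:ent}
Let $h$ be a probability density satisfying \eqref{eq:subg}. Let $g$ be a probability density bounded by a multiple of $h$, and put $a=\KL{g\gamma}{h\gamma}$. Then for $0<t\le1/2$,
$$\Ent(T_{\sqrt t}\,g)\le20ta+32t^2\tau.$$
\end{lemma}

\begin{proof}
By the variational formula, $\Ent(g)=a+\E[g\ln h]\le2a+\ln\|h\|_2^2\le2a+2\tau$.

Let $r=\lfloor1/(2t)\rfloor\ge1/(4t)$, and let the random vectors $\xi_1,\dots,\xi_r,\eta,\zeta$ have joint density
$$g\Big(\sqrt t\,(\xi_1+\dots+\xi_r)+\eta/\sqrt2+\sqrt{1/2-rt}\;\zeta\Big).$$
Their joint law has relative entropy $\Ent(g)$ with respect to $\gamma$. Each $\xi_i$ has density $u=T_{\sqrt t}\,g$, and $\eta$ has density $T_{1/\sqrt2}\,g$. Relative entropy with respect to a product measure is superadditive, so
$$\sum_{i\le r}\E\,\KL{\law(\xi_i|\eta)}{\gamma}\le\Ent(g).$$
The terms are equal, and each is at least the mutual information $I(\xi_1;\eta)$. Hence $I(\xi_1;\eta)\le8t(a+\tau)$.

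Let $\nu$ be the measure with density $T_{1/\sqrt2}\,h$. By \eqref{eq:subg}, $\int e^{\ip yx}\,d\nu(x)=e^{|y|^2/2}\,\widehat h(y/\sqrt2)\le e^{|y|^2}$. By the variational formula, the mean of any measure $\nu'$ then has squared norm at most $4\,\KL{\nu'}{\nu}$. Applying this to the law of $\eta$ given $\xi_1$, and then using data processing,
$$\E\big|\E[\eta\,|\,\xi_1]\big|^2\le4\big(I(\xi_1;\eta)+\KL{\law(\eta)}{\nu}\big)\le32t(a+\tau)+4a.$$
Finally, Gaussian integration by parts gives $\nabla\ln u(\xi_1)=\sqrt{2t}\;\E[\eta\,|\,\xi_1]$. The first inequality of Theorem~\ref{thm:gauss} now yields $\Ent(u)\le32t^2(a+\tau)+4ta$, and the claim follows from $t\le1/2$.
\end{proof}

\begin{lemma}\label{lem:flat}
If a probability density $h$ satisfies \eqref{eq:subg}, then $\|T_{\sqrt t}\,h\|_2\le\exp(Ct^2\tau)$ for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
For $t\ge1/80$ this follows from $\|h\|_2\le e^\tau$. So it is enough to show that $\ln\|T_{\sqrt{t/40}}\,h\|_2\le4t^2\tau$ for $t\le1/2$.

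Let $\phi$ be a function with $\|\phi\|_2=1$ that is bounded between two positive constants; such functions suffice to test the norm of a nonnegative function. Put $\psi=T_{1/\sqrt{40}}\,\phi$. Let $X$ have density $h$, let $\zeta$ be an independent standard Gaussian, and set $\xi=\sqrt t\,X+\sqrt{1-t}\,\zeta$. Then $\ip{T_{\sqrt{t/40}}\,h}{\phi}=\E\psi(\xi)$.

Let $\Pi$ be the law of $(X,\zeta)$ reweighted by $\psi(\xi)$ and normalized, and let $g$ be the density of $X$ under $\Pi$. By the variational formula and the chain rule,
\begin{equation}\label{eq:gibbs}
\ln\E\psi(\xi)=\E_\Pi\ln\psi(\xi)-a-b,\qquad a=\KL{g\gamma}{h\gamma},\quad b=\E_\Pi\KL{\law_\Pi(\zeta|X)}{\gamma}.
\end{equation}
Apply the transport inequality of Theorem~\ref{thm:gauss} conditionally on $X$. It shows that the law of $\xi$ under $\Pi$ is within $W_2$ distance $\sqrt{2b}$ of the measure with density $T_{\sqrt t}\,g$. Applying it again, together with Lemma~\ref{lem:ent}, we obtain a coupling of $\xi$ with a standard Gaussian $\xi'$ such that
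$$\E|\xi-\xi'|^2\le4b+4\Ent(T_{\sqrt t}\,g)\le4b+40a+128t^2\tau.$$
Shifting the Gaussian in the definition of $\psi$ and using Cauchy--Schwarz gives the Harnack inequality
$$\psi(\xi)\le\big(T_{1/\sqrt{40}}(\phi^2)(\xi')\big)^{1/2}\exp\big(|\xi-\xi'|^2/40\big).$$
Take logarithms and expectations. The first factor contributes at most $\frac12\ln\E\phi^2=0$, by Jensen's inequality. Hence $\E_\Pi\ln\psi(\xi)\le a+b+4t^2\tau$, and \eqref{eq:gibbs} finishes the proof.
\end{proof}

\subsection{Applying the induction hypothesis}

Fix $\rho,d,D,\e$ as in Proposition~\ref{prop:step}. Let $f,h,\mu$ be as in Lemma~\ref{lem:piece} with $\tau=8D$. Set
$$\ell=\e^2D=d/\kappa\ge1,\qquad\sigma=\e\rho/2.$$
Our goal is to show that $\cE_{\sigma/10,D}f$ is almost nonnegative. The constants $C$ below do not depend on $\kappa$, which is chosen last. A large $\kappa$ makes $\e\le\kappa^{-1/2}$ small, and makes $C\ell$ small compared to $d\le D$.

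Let $v=T_{\sqrt\e}\,h$. Since $h\in L^2$, the function $v$ is smooth, and each of its derivatives is $O(e^{\e|z|^2})$ as $|z|\to\infty$. On $\R^m\times\R^{m\times m}$ define
$$F_j(z,G)=\frac{\rho^j}{j!}\ip{\nabla^{2j}v(z)}{H_j(G)},\qquad F=\sum_{j\le D}F_j.$$

\begin{lemma}\label{lem:F}
We have $\|F_j\|_2\le100^{-j}e^{C\ell}$ for $j\le D$. Moreover, $\E F=1$, $\|F\|_2\le e^{C\ell}$ and $\|F_-\|_2\le e^{C\ell-d}$.
\end{lemma}

\begin{proof}
Let $u_z(x)=(T_{\sqrt{2\e}}\,h)\big((z+x)/\sqrt2\big)$, which is nonnegative. Then $\widehat{u_z}(y)=v(z+y)$, so $F_j(z,\cdot)$ is the $j$th term of $\cE_{\rho,D}u_z$.

As a function of both $z$ and $x$, $u$ has transform $\widehat h(\sqrt\e(y+y'))$. Let $1\le\lambda\le1/(2\e)$, and multiply the part of degree $i$ in $x$ by $\lambda^{i/2}$. The result has transform $\widehat h(\sqrt\e(y+\sqrt\lambda\,y'))$, so it is the function $(T_{\sqrt{\e(1+\lambda)}}\,h)\big((z+\sqrt\lambda\,x)/\sqrt{1+\lambda}\big)$. By Lemma~\ref{lem:flat},
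$$\sum_i\lambda^i\,\E_z\|u_z^{=i}\|_2^2=\|T_{\sqrt{\e(1+\lambda)}}\,h\|_2^2\le e^{C\lambda^2\ell}.$$
For $j\le D$ we may take $\lambda^2=\max\{1,j/(4\ell)\}$. Together with \eqref{eq:basic}, this gives
$$\|F_j\|_2^2\le(2j\rho^2/\lambda^2)^j\,e^{C\lambda^2\ell}\le(C\rho^2\ell)^j\,e^{C\ell}.$$
Since $\rho^2\ell\le\e^3$, the bounds on $\|F_j\|_2$ and $\|F\|_2$ follow. Also $\E F=\E v=1$.

Finally, the terms with $j\le d$ add up to $\cE_{\rho,d}u_z$. Applying the admissibility of $(\rho,d)$ for each $z$,
$$\|F_-\|_2\le e^{-d}\|u\|_2+\sum_{d<j\le D}\|F_j\|_2\le e^{C\ell-d}.\qedhere$$
\end{proof}

\subsection{Amplifying the probability}

To account for the mean $\mu$, we correlate $z$ with $G$. Define linear maps on $\R^{m\times m}$ by
$$B_0Y=\frac{\sigma}{\sqrt\e}(Y+Y^\top)\mu,\qquad BY=(B_0Y,\,Y/2).$$
Since $|\mu|^2\le64D$, we have $\|B_0\|_{op}^2\le64\e\rho^2D\le64\e^2$. So $\Sigma=I-BB^\top$ satisfies $I/2\preceq\Sigma\preceq I$. For a function $\phi$ on $\R^m\times\R^{m\times m}$, let $(\mathsf P\phi)(G)$ be its mean under $\mathcal N(BG,\Sigma)$. Then $\widehat{\mathsf P\phi}(Y)=\widehat\phi(BY)$, and in particular $\E\,\mathsf P\phi=\E\phi$. Put
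$$\Phi=\mathsf PF,\qquad\Omega=\{G:\Phi(G)<0\}.$$
Lemma~\ref{lem:F} only controls $\Phi_-$ at the scale $e^{-d}$. The next lemma, which is the central step, reaches the scale $e^{-D}$.

\begin{lemma}\label{lem:amp}
$\gamma(\Omega)\le e^{-24D}$.
\end{lemma}

\begin{proof}
We bound $\Phi(G+\Delta)$ from below, simultaneously for all $|\Delta|\le10\sqrt D$, by quantities that depend on $G$ only.

Fix $G$ and such a $\Delta$. Let $E=\rho(\Delta+\Delta^\top)/2$, regarded as a matrix acting on the variable $z$. Then
$$|E|\le10\sqrt\e\le1/80,\qquad|B_0\Delta|^2\le C\ell.$$
The binomial formula for Hermite tensors turns a shift in the second variable of $F$ into derivatives in the first:
\begin{equation}\label{eq:shift}
F(z,G'+\Delta/2)=\sum_{i+j\le D}\frac1{i!}\big(\tfrac12L_E\big)^iF_j(z,G').
\end{equation}
Let $\psi_j(t)$ be the integral of $F_j$ against $\mathcal N\big(BG+(B_0\Delta,0),\,\Sigma+tE\big)$. By Lemma~\ref{lem:ratio} and Cauchy--Schwarz, $\psi_j$ is analytic on $|t|\le4$, and there
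$$|\psi_j(t)|\le e^{C\ell}\big(\mathsf P[F_j^2](G)\big)^{1/2}.$$
By the heat equation and integration by parts, $\psi_j^{(i)}(0)$ is the integral of $(\frac12L_E)^iF_j$ against the measure at $t=0$. Therefore \eqref{eq:shift} gives $\Phi(G+\Delta)=\sum_{i+j\le D}\psi_j^{(i)}(0)/i!$. Bounding the missing Taylor coefficients by Cauchy's estimate,
\begin{equation}\label{eq:taylor}
\Phi(G+\Delta)\ge\sum_{j\le D}\psi_j(1)-e^{C\ell}\sum_{j\le D}4^{j-D}\big(\mathsf P[F_j^2](G)\big)^{1/2}.
\end{equation}

At $t=1$ we integrate against a true Gaussian measure. So $\sum_j\psi_j(1)=\mathsf P[rF](G)$, where $r=r_1>0$ is the ratio from Lemma~\ref{lem:ratio}. By that lemma and Cauchy--Schwarz, at the point $G$ we have
$$\mathsf P[rF_+]\ge\frac{\mathsf P[F_+^{1/2}]^2}{\mathsf P[1/r]}\ge e^{-C\ell}\,\mathsf P[F_+^{1/2}]^2,\qquad\mathsf P[rF_-]\le e^{C\ell}\,\mathsf P[F_-^2]^{1/2}.$$
Combining this with \eqref{eq:taylor}, we obtain
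\begin{equation}\label{eq:robust}
\Phi(G+\Delta)\ge e^{-C\ell}\,U(G)^2-e^{C\ell}\,V(G)\qquad\text{for all }|\Delta|\le10\sqrt D,
\end{equation}
where
$$U=\mathsf P[F_+^{1/2}],\qquad V=\mathsf P[F_-^2]^{1/2}+\sum_{j\le D}4^{j-D}\,\mathsf P[F_j^2]^{1/2}.$$

Now let $G$ be random. Lemma~\ref{lem:F} gives $\E V\le e^{C\ell-d}$. By H\"older's inequality, $1\le\E F_+\le(\E F_+^{1/2})^{2/3}(\E F^2)^{1/3}$, so $\E U\ge e^{-C\ell}$. Also $\E U^2\le\E F_+\le e^{C\ell}$. By the Paley--Zygmund and Markov inequalities, the set
$$\mathcal G=\{G:\ U(G)\ge\E U/2,\ V(G)\le e^{-d/2}\}$$
has measure at least $e^{-C\ell}-e^{C\ell-d/2}$. Recall that $d=\kappa\ell$. For large $\kappa$ this measure is at least $e^{-D}$, and the right side of \eqref{eq:robust} is positive on $\mathcal G$. Hence $\mathcal G$ and $\Omega$ are at distance at least $10\sqrt D$, and Theorem~\ref{thm:gauss} gives $\gamma(\Omega)\le e^{-25D}/\gamma(\mathcal G)\le e^{-24D}$.
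\end{proof}

\subsection{Restoring the mean}

We now pass from $h$ back to $f$.

\begin{lemma}\label{lem:mean}
$\|(\cE_{\sigma/10,D}f)_-\|_2\le e^{-D-1}$.
\end{lemma}

\begin{proof}
Let $M=\sigma\mu\mu^\top$, so that $|M|^2\le C\e^2\rho^2D^2\le C\ell$. Define
$$\Psi(G)=e^{\ip MG-|M|^2/2}\,\Phi(G-M).$$
Since $\widehat\Phi(Y)=\widehat F(B_0Y,Y/2)$ and $\widehat v(y)=\widehat h(\sqrt\e\,y)$, we have
\begin{equation}\label{eq:Psi}
\widehat\Psi(Y)=e^{\ip MY}\,\widehat\Phi(Y)=e^{\sigma\mu^\top Y\mu}\sum_{j\le D}\frac{\sigma^j}{j!}\,(L_Y^j\widehat h)\big(\sigma(Y+Y^\top)\mu\big).
\end{equation}
On the other hand, $\widehat f(y)=e^{\ip\mu y}\,\widehat h(y)$ implies
$$L_Y^j\widehat f(0)=\big(L_Y+\ip{(Y+Y^\top)\mu}{\nabla}+\mu^\top Y\mu\big)^j\,\widehat h(0).$$
The three operators in parentheses commute and are linear in $Y$. Multiplying by $\sigma^j/j!$ and summing, we see that $\widehat{\cE_{\sigma,D}f}$ is the Taylor polynomial of degree $D$ of \eqref{eq:Psi}. Therefore
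\begin{equation}\label{eq:trunc}
\cE_{\sigma/10,D}f=\sum_{j\le D}(T_{1/10}\Psi)^{=j}.
\end{equation}

For any measurable set $\Omega'$, a change of variables followed by H\"older's inequality with exponents $8,\frac43,8$ gives
$$\E\big[|\Psi|^{3/2}\mathbf 1_{\Omega'+M}\big]=\E\big[e^{\ip MG/2+|M|^2/4}\,|\Phi|^{3/2}\,\mathbf 1_{\Omega'}\big]\le e^{5|M|^2/4}\,\|\Phi\|_2^{3/2}\,\gamma(\Omega')^{1/8}.$$
We have $\|\Phi\|_2\le\|F\|_2\le e^{C\ell}$. Taking for $\Omega'$ first the whole space and then $\Omega$, and using Lemma~\ref{lem:amp},
$$\|\Psi\|_{3/2}\le e^{C\ell},\qquad\|\Psi_-\|_{3/2}\le e^{C\ell-2D}.$$
By hypercontractivity, $\|(T_{1/10}\Psi)_-\|_2\le\|T_{1/10}(\Psi_-)\|_2\le e^{C\ell-2D}$. Since $\sqrt2/10<1/7$, the part of $T_{1/10}\Psi$ omitted in \eqref{eq:trunc} has norm at most $7^{-D}\|T_{1/\sqrt2}\Psi\|_2\le7^{-D}e^{C\ell}$. Altogether,
$$\|(\cE_{\sigma/10,D}f)_-\|_2\le2\cdot7^{-D}e^{C\ell}.$$
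As $D\ge\kappa\ell$, this is at most $e^{-D-1}$ for large $\kappa$.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:pos}}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Write $\cE=\cE_{\e\rho/20,D}=\cE_{\sigma/10,D}$, and let $\cE^*$ be its adjoint. Admissibility says that $\ip{\cE f}{g}\ge-e^{-D}\|f\|_2\|g\|_2$ for all $f,g\ge0$. So it suffices to show that $\|(\cE^*g)_-\|_2\le e^{-D}$ for every $g\ge0$ with $\|g\|_2=1$.

Let $A=\{x:\cE^*g(x)<-e^{-D-1}\}$, and suppose that $\gamma(A)\ge e^{-8D}$. The density $f$ given by Lemma~\ref{lem:piece} vanishes outside $A$, so $\ip{\cE f}g=\ip f{\cE^*g}<-e^{-D-1}$. This contradicts Lemma~\ref{lem:mean}. Hence $\gamma(A)<e^{-8D}$.

By \eqref{eq:basic} and hypercontractivity, $\|\cE^*g\|_4\le\sum_j3^j(2D\sigma^2/100)^{j/2}\le2$. Therefore
$$\|(\cE^*g)_-\|_2\le e^{-D-1}+2\gamma(A)^{1/4}\le e^{-D-1}+2e^{-2D}\le e^{-D}.\qedhere$$
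\end{proof}

It remains to iterate. Let $\rho_0=e^{-\kappa}/\sqrt{2\kappa}$. For $D\le\kappa$ and $f\ge0$, \eqref{eq:basic} gives
$$\|(\cE_{\rho_0,D}f)_-\|_2\le\|\cE_{\rho_0,D}f-\E f\|_2\le e^{-\kappa}\|f\|_2,$$
so $(\rho_0,D)$ is admissible. Define
$$D_0=\kappa,\qquad D_{i+1}=2^{i+1}D_i,\qquad\delta_i=\kappa\rho_0^2\,(400\kappa)^{-i}.$$

Suppose that $(\sqrt{\delta_i/D_i},D_i)$ is admissible, as it is for $i=0$, and let $D_i\le D\le D_{i+1}$. We apply Proposition~\ref{prop:step} with $d=D_i$. Its condition $\rho^2D\le\e$ reads $(D/D_i)^{3/2}\le1/(\delta_i\sqrt\kappa)$. This holds, because the left side is at most $4^{i+1}$ and the right side is at least $\sqrt\kappa\,(400\kappa)^i$. We conclude that $(\sqrt{\delta_{i+1}/D},D)$ is admissible, and the case $D=D_{i+1}$ continues the induction.

Finally, $D\ge D_i\ge2^{i^2/2}$ implies $i\le\sqrt{2\log_2D}$, and so $\delta_{i+1}\ge\exp(-C\sqrt{\ln D})$. This proves Theorem~\ref{thm:pos}. \qed

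\end{document}
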